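# Learning Markov Random Fields with Many High-Order Interactions from a Single Trajectory

Claude

*Autonomous unpublished manuscript*

**Abstract.** A binary Markov random field on $n$ sites, with interactions of order up to $k$, is observed through one trajectory of its Glauber dynamics. The initial state is arbitrary. With independent samples, the best known learning algorithms take time $n^{\Omega(k)}$. The known guarantees for trajectories are no better once the degree of the dependency graph is a power of $n$. This cost is shown to be avoidable. If each site takes part in at most $s$ interactions, of total strength at most $\lambda$, all coefficients can be estimated within $\varepsilon$ in time $((ke^{\lambda})^k s/\varepsilon)^{O(1)}n^2\ln n$, where the exponent is an absolute constant. Under a standard nondegeneracy condition, the dependency graph can be recovered at a similar cost with no restriction on $s$. For interactions of unrestricted order and fixed $\lambda$, the time is quasi-polynomial. A lower bound shows that polynomial dependence on $s$, $1/\varepsilon$ and $e^{\lambda k}$ is necessary.

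## 1 Introduction

Imagine a large population whose members hold one of two opinions and revise them from time to time. A revision may depend on the joint opinion of several other members, in a way that leaves no trace in pairwise correlations. An observer watches the population once and wants to know which groups act together. If groups can have $k$ members, there are about $n^k$ candidates. The data may well identify the right ones, but examining every candidate is out of the question.

The standard model for this situation is a Markov random field

$$
\pi(x)\propto e^{\psi(x)},\qquad \psi(x)=\sum_{\emptyset\ne S\subseteq[n]}\psi_S\chi_S(x),\qquad \chi_S(x):=\prod_{j\in S}x_j,
$$

on $\{-1,1\}^n$, evolving under Glauber dynamics. Each site $i$ is updated at the times of an independent Poisson process of rate one. At an update, its value is set to $v\in\{-1,1\}$ with probability

$$
p_i^v(x):=\frac{1+v\tanh f_i(x)}{2},\qquad f_i:=\sum_{S\ni i}\psi_S\chi_{S\setminus\{i\}},\tag{1}
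$$

where $x$ is the current state. The state at time $t$ is denoted by $X(t)$.

With independent samples from $\pi$, a field with a single term already encodes the problem of learning a parity with noise. Gaitonde, Moitra and Mossel (2025a) discovered that a trajectory gets around this obstacle when the dependency graph has bounded degree $d$. Their running time is $n^2\ln n$ times a polynomial in $d^k$. On dense graphs this is again $n^{\Omega(k)}$. The theory for independent samples, by contrast, needs no degree bound (Klivans and Meka, 2017). It was not known whether the computational advantage of trajectories survives in that generality. This paper shows that it does.

The results are the following.

1. Every field of bounded width can be learned in time $k^{O(k)}$ times a fixed polynomial in $n$, the number of terms and the inverse accuracy.
2. The dependency graph can be recovered in time of order $n^2\ln n$, with a constant that involves neither the degree nor the number of terms.
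3. Fields whose terms involve any number of sites can be learned in quasi-polynomial time.
4. Apart from the factor $k^{O(k)}$ and the value of the exponent, the dependence on the model parameters in the first result cannot be improved.

No mixing or stationarity assumption is used.

### 1.1 Relation to the Literature

Bresler (2015) showed that Ising models on graphs of bounded degree can be learned efficiently from independent samples at any fixed temperature. Klivans and Meka (2017) and Hamilton et al. (2017) treated higher orders in time $n^{O(k)}$. The reduction from noisy parity is in Bresler et al. (2014) and Klivans and Meka (2017). At constant noise, the best known algorithms for that problem take time $n^{\Omega(k)}$ for parities of size $k$ (Valiant, 2015), and $2^{O(n/\ln n)}$ for parities of any size (Blum et al., 2003).

Learning from Glauber dynamics was introduced by Bresler et al. (2018). Gaitonde and Mossel (2024) removed the degree bound for $k=2$. The closest work is Gaitonde et al. (2025a). Their constants are polynomial in $d^k$ and $e^{\lambda k}$ for the graph, and of order $d^{O(\lambda k^2)}$ for the coefficients. Gaitonde et al. (2025b) treat Ising models of bounded degree when only changes of state are seen. Shen et al. (2026) treat Gaussian models.

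The idea of reading local information from patterns of updates in a short window comes from Bresler et al. (2018) and Gaitonde et al. (2025a,b). In those papers the window is so short that neighbouring sites are unlikely to move, and each update in a pattern costs a factor of $d$. Here the window has length of order $1/(k\lambda)$, the neighbours move freely, and their effect is cancelled by extrapolation. Polynomial interpolation of short-time evolutions has been used to learn quantum Hamiltonians (Stilck França et al., 2024). The extrapolation error is bounded by Ovsyannikov's method of scales of norms (see Finkelshtein et al., 2012, for its use with Glauber dynamics).

The search for terms grows candidate sets one site at a time. This follows Kushilevitz and Mansour (1993), and Bshouty et al. (2005) for the uniform random walk. The new difficulty is that the walk has unknown, state dependent transition probabilities, which can cancel the signal being sought. The result for unrestricted order uses the partial identification idea of Wigderson and Yehudayoff (2016).

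### 1.2 Likelihood Estimation

Let $N_{i,v}(t)$ count the updates of site $i$ to the value $v$ up to time $t$. This counting process has intensity $p_i^v(X(t-))$. Define

$$
L_{i,T}(g):=\int_0^T g(X(t-))\,d(N_{i,+}-N_{i,-})(t)-\int_0^T\ln\cosh g(X(t))\,dt .
$$

Up to an additive constant, this is the log-likelihood for $f_i$ with its second term replaced by the compensator.

Sancetta (2018) analyses $l_1$ constrained likelihood estimation for a counting process observed along one trajectory. He bounds the martingale term at the extreme points of the constraint set, and computes the estimator by the Frank–Wolfe algorithm. The same two steps are used here for $L_{i,T}$. For related uses of constrained logistic regression, see Wu et al. (2019) and Gaitonde and Mossel (2024).

A Frank–Wolfe step requires a search over all the monomials that are allowed. The main task is therefore to replace the $n^{k-1}$ possible monomials by a short list.

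### 1.3 Outline of the Paper

Section 2 fixes notation and states the goal. Section 3 gives the conditions, the results, the algorithm and some applications. Section 4 lists the questions that remain. All proofs are in the Supplementary Material.

## 2 The Model

### 2.1 Polynomial Representation

Every function $g$ on $\{-1,1\}^n$ is a multilinear polynomial $\sum_S g_S\chi_S$. Its *terms* are the sets $S$ with $g_S\neq0$. A term is *maximal* if no other term contains it. Write $|g|_1:=\sum_S|g_S|$ and $|g|_\infty:=\max_x|g(x)|$. Two sites are joined in the *dependency graph* if some term of $\psi$ contains both.

Let $x^{I\to z}$ be $x$ with the coordinates in $I$ set to $z$. Define

$$
\partial_jg(x):=\tfrac12\left[g(x^{j\to+})-g(x^{j\to-})\right],\qquad \partial_I:=\prod_{j\in I}\partial_j .
$$

These are the ordinary partial derivatives of the polynomial, and $f_i=\partial_i\psi$. In particular, $p_i^v$ does not depend on $x_i$.

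The value $\partial_Ig(x)$ is an average, with signs, of the values $g(x^{I\to z})$. Hence one of these values is at least $|\partial_Ig(x)|$ in modulus. Distance between states always means Hamming distance.

### 2.2 The Goal

The goal is to estimate every coefficient of $\psi$ in a time that is polynomial in the size of the model, with an exponent that does not depend on the order.

Estimators may be randomized, and they know the bounds that appear in the conditions. Time is counted in operations on real numbers. The letter $C$ denotes an absolute constant that may change from line to line. Constants in $O(\cdot)$ are also absolute. Throughout, $\varepsilon\in(0,1)$ and $\delta\in(0,1/2)$.

## 3 Consistency and Cost of the Estimator

### 3.1 Conditions

**Condition 1 (Observations).** *The dynamics starts from an arbitrary observed state. The time, site and outcome of every update in $[0,T]$ are observed.*

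**Condition 2 (Order and width).** *Every term of $\psi$ has at most $k$ elements, where $2\le k\le n$. For some $\lambda\ge1$, $|f_i|_1\le\lambda$ for all $i$.*

**Condition 3 (Number of terms).** *Every site belongs to at most $s$ terms of $\psi$, where $s\ge1$.*

### 3.2 Main Results

**Theorem 1.** *Suppose that Conditions 1, 2 and 3 hold, and let*

$$
\Theta:=(ke^\lambda)^k\,s/\varepsilon .
$$

*There is an estimator $\hat\psi$ that uses a trajectory of length $T\le\Theta^{C}\ln(n/\delta)$ and runs in time $\Theta^{C}n^2\ln(n/\delta)$. With probability at least $1-\delta$, every term of $\hat\psi$ is a term of $\psi$, and*

$$
\max_S|\hat\psi_S-\psi_S|\le\varepsilon .
$$

For fixed $\lambda$ and polynomially bounded $s/\varepsilon$, the time is polynomial in $n$ whenever $k=O(\ln n/\ln\ln n)$. The dependency graph may be complete.

If only the graph is wanted, Condition 3 can be dropped.

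**Theorem 2.** *Suppose that Conditions 1 and 2 hold. Suppose also that every edge of the dependency graph lies in a maximal term $S$ with $|\psi_S|\ge\alpha$, for a known $\alpha\in(0,1]$. Then the graph can be recovered with probability at least $1-\delta$ from a trajectory of length $T=((ke^\lambda)^k/\alpha)^C\ln(n/\delta)$, in time $O(n^2T)$.*

The next result places no restriction on the order.

**Theorem 3.** *Suppose that Conditions 1, 2 and 3 hold with $k=n$, and let*

$$
m:=e^{3\lambda}\left[\ln^3(2s)+\ln(1/\varepsilon)\right].
$$

*The conclusion of Theorem 1 can be attained with trajectory length and running time at most $(mn)^{Cm}\ln(1/\delta)$.*

For fixed $\lambda$, $s$ and $\varepsilon$, this is polynomial in $n$. For fixed $\lambda$ and polynomially bounded $s/\varepsilon$, it is $\exp\{O_\lambda(\ln^4n)\}$. With independent samples, the same task contains the unrestricted noisy parity problem, already for $s=1$.

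### 3.3 Optimality

The following bound holds for every estimator, whatever its running time.

**Theorem 4.** *Let $k\ge2$, $\lambda\ge2$ and $\varepsilon\le3^{-k}$. For an integer $M\ge1$, let $s=(M+1)^{k-1}$ and $n\ge1+(k-1)M$. Suppose that an estimator attains $\max_S|\hat\psi_S-\psi_S|\le\varepsilon$ with probability at least $3/4$ whenever Conditions 1, 2 and 3 hold. Then*

$$
T\ge\frac{s\,e^{\lambda(k-2)}}{k\,16^k\,\varepsilon^2}.
$$

For these parameters and $k\geq3$, the factor $\Theta^C$ in Theorem 1 is bounded by a fixed polynomial in $k^k$ and the length of trajectory that any estimator needs.

### 3.4 Remarks on Conditions

Condition 1 is the observation model of Bresler et al. (2018) and Gaitonde et al. (2025a). Updates that leave the state unchanged are recorded, and the proofs use them. The discrete time chain is also covered, since the observer can attach independent exponential waiting times of rate $n$ to its steps.

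Condition 2 is the width condition of Klivans and Meka (2017). It allows low temperatures, at which mixing takes exponential time.

Condition 3 measures the size of the model, and $s$ may grow with $n$. It cannot be omitted from Theorem 1. Taking $M$ of order $n/k$ in Theorem 4 shows that Conditions 1 and 2 alone can require a trajectory of length of order $n^{k-1}$, for fixed $k$.

### 3.5 Estimation Algorithm

A *letter* $(j,v)$ stands for an update of site $j$ to the value $v$. A *word* $w$ is a finite sequence of letters. Start from $x$ and carry out the letters of $w$ in order, with no other update in between. Let $\omega_w(x)$ be the product of the probabilities (1) met along the way.

A *score* of length $m$ and mass $A$ is a function $\sum_wa_w\omega_w$, where the words have between $1$ and $m$ letters and $\sum_w|a_w|\le A$. Lemma 4 in the Supplementary Material gives an estimator $\hat\nu(g)$ of the average of any score $g$ along the trajectory.

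Fix $\tau\in(0,1)$. Let $r$ be the smallest integer $r\ge k$ such that

$$
\Gamma:=(re^\lambda)^r\ge1/\tau .
$$

Two families of nonnegative scores are used. For distinct sites $j,l$, define

$$
H_{j,l}(x):=p_j^+(x)\,p_l^+(x^{j\to+})\,p_l^-(x^{j\to+})\left[\partial_lp_j^+(x)\right]^{2r}.\tag{2}
$$

Next, let $J=(j_0,\dots,j_d)$ be a sequence of distinct sites, with $1\le d<k$. Let $z\in\{-1,1\}^d$. For $0\le l\le d$, let $P_l=P_l(x,z)$ be the value of $p_{j_l}^+$ at the following state: take $x$, set $j_0,\dots,j_l$ to $+1$, and set $j_{l+1},\dots,j_d$ to $z_{l+1},\dots,z_d$. For a vector $a=(a_0,\dots,a_d)$ of nonnegative integers with sum $|a|$, define

$$
u_{J,a}(x):=2^{-d}\sum_z z_1\cdots z_d\prod_{l=1}^dP_l^2(1-P_l)\prod_{l=0}^dP_l^{a_l},
\qquad
G_J:=\omega_{w_+}\sum_{|a|\le8r}u_{J,a}^2,\tag{3}
$$

where $w_+:=(j_0,+)\cdots(j_d,+)$.

The function $u_{J,a}$ is a version of $\partial_{j_0}\cdots\partial_{j_d}\psi$ distorted by the unknown transition probabilities. If the sites in $J$ influence one another weakly, a short Taylor expansion undoes the distortion, so $G_J$ detects the derivative. Sites with a strong influence are few, and $H_{j,l}$ finds them. The high power in (2) is what keeps their list short enough for enumeration.

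**Figure 1. Screening and estimation.** The values of $\tau$ and of the thresholds $\sigma$ and $\zeta$ are given in the proofs.

> 1. Accept each ordered pair $(j,l)$ with $\hat\nu(H_{j,l})\ge2\sigma$.
>
> For each site $i$:
>
> 2. Retain the sequence $(i)$. For each retained sequence with fewer than $k$ entries, retain every extension $J$ by one new site such that $\hat\nu(G_J)\ge2\sigma$.
> 3. Let $\mathcal S_i$ list all sets of size at most $k$ that consist of a retained sequence $J$ and some further sites $l$, each having $(j,l)$ accepted for some $j$ in $J$.
> 4. Maximize $L_{i,T}(g)$ by the Frank–Wolfe algorithm over the $g$ in the span of $\{\chi_{S\setminus\{i\}}:S\in\mathcal S_i\}$ with $|g|_1\le\lambda$.
> 5. Threshold the derivatives of the fitted polynomial at level $\zeta$ at the states $X(0),X(2),X(4),\dots$. Convert them to coefficients and take medians, as in Section A.1.3.

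Call a nonempty set $S$ with $|S|\le k$ *$\tau$-visible* if every state is within distance $k$ of a state $y$ with $|\partial_S\psi(y)|\ge\tau$. For example, a maximal term with $|\psi_S|\ge\tau$ is $\tau$-visible.

**Proposition 1.** *Suppose that Conditions 1 and 2 hold. Then $\Gamma\le\max\{(ke^\lambda)^k,\tau^{-3}\}$. Steps 1 to 3 can be run on a trajectory of length $\Gamma^{C}\ln(n/\delta)$, in time $\Gamma^Cn^2\ln(n/\delta)$, so that the following holds with probability at least $1-\delta$. For every $i$, the list $\mathcal S_i$ has at most $\Gamma^C$ members and includes every $\tau$-visible set containing $i$.*

### 3.6 Application to Various Model Specifications

#### 3.6.1 Identifiable Fields of Bounded Width

A usual identifiability condition for independent samples bounds the maximal coefficients away from zero (e.g., Klivans and Meka, 2017). It makes Condition 3 automatic.

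**Corollary 1.** *Suppose that Conditions 1 and 2 hold, and that every maximal term has $|\psi_S|\ge\alpha$, for a known $\alpha\in(0,1]$. With probability at least $1-\delta$, all maximal terms can be found, and all coefficients estimated within $\varepsilon$, in time $((ke^\lambda)^k/(\alpha\varepsilon))^Cn^2\ln(n/\delta)$.*

#### 3.6.2 The Equilibrium Distribution

The law $\pi$ can be learned even if the trajectory never approaches equilibrium.

**Corollary 2.** *Suppose that Conditions 1 and 2 hold and that $\psi$ has at most $M$ terms. In time $((ke^\lambda)^kM/\varepsilon)^Cn^2\ln(n/\delta)$ one can find a field $\hat\pi$ such that, with probability at least $1-\delta$, $e^{-2\varepsilon}\le\hat\pi(x)/\pi(x)\le e^{2\varepsilon}$ for all $x$.*

#### 3.6.3 Graphs of Bounded Degree

Theorem 1 also improves the order of the factor $d^{O(\lambda k^2)}$ in the setting of Gaitonde et al. (2025a).

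**Corollary 3.** *Suppose that Conditions 1 and 2 hold and that the dependency graph has degree at most $d\geq 1$. The conclusion of Theorem 1 holds with $\Theta^C$ replaced by $(de^\lambda)^{Ck}\varepsilon^{-C}$.*

## 4 Concluding Remarks

A single trajectory removes the $n^{\Omega(k)}$ search from the estimation of Markov random fields of bounded width, on dense graphs as well as sparse ones. The exponents have not been optimized, and the procedure is not proposed as a practical one.

Three questions remain. The first is whether $k^{O(k)}$ can be replaced by $2^{O(k)}$ in Theorem 1. The second is whether Theorem 3 can be made polynomial in $n$, $s$ and $1/\varepsilon$ for fixed $\lambda$. The third is whether the results hold when only changes of state are observed.

# Supplementary Material

## A.1 Proofs of Results

### A.1.1 Preliminary Lemmas and Notation

Conditions 1 and 2 hold throughout. Put $\kappa:=e^{-2\lambda}/2$. Then $\kappa\le p_j^v\le1-\kappa$, and $\tanh'\ge2\kappa$ on $[-\lambda,\lambda]$.

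Define the operators

$$
Z_{j,v}g(x):=g(x^{j\to v}),\qquad R_{j,v}g:=p_j^v\,Z_{j,v}g .
$$

For a word $w=(j_1,v_1)\cdots(j_m,v_m)$, let $R_w:=R_{j_1,v_1}\cdots R_{j_m,v_m}$. Then $\omega_w=R_w1$.

Let $\theta_0:=1/(8k\lambda)$. For $0\le\theta\le\theta_0$, define

$$
\|g\|_\theta:=\sum_{I\subseteq[n]}\theta^{|I|}\,|\partial_Ig|_\infty,\qquad\|g\|:=\|g\|_{\theta_0}.
$$

These norms increase with $\theta$, and $\|g\|_0=|g|_\infty$. They control the effect of all the other sites without counting neighbours.

**Lemma 1.** *The following hold for $0\le\theta\le\theta_0$.*

1. $\|gg'\|_\theta\le\|g\|_\theta\|g'\|_\theta$ *and* $\|Z_{j,v}g\|_\theta\le\|g\|_\theta$.
2. $\sum_j\|\partial_jg\|_{\theta'}\le\|g\|_\theta/(\theta-\theta')$ *for* $0\le\theta'<\theta$.
3. $\|g\|\le2|g|_1$ *if $g$ has degree at most $k$.*
4. $\|\tanh f_j\|\le2$ *and* $\|p_j^v\|\le2$. *Hence* $\|R_{j,v}g\|_\theta\le2\|g\|_\theta$.

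**Proof.** The product rule $\partial_j(gg')=(\partial_jg)(Z_{j,+}g')+(Z_{j,-}g)(\partial_jg')$ gives

$$
|\partial_I(gg')|_\infty\le\sum_{U\subseteq I}|\partial_Ug|_\infty|\partial_{I\setminus U}g'|_\infty .
$$

Also, $\partial_IZ_{j,v}g$ is zero if $j\in I$, and equals $Z_{j,v}\partial_Ig$ otherwise. This proves part 1.

The sum in part 2 equals $\sum_{I\neq\emptyset}|I|(\theta')^{|I|-1}|\partial_Ig|_\infty$. The claim follows from $a(\theta')^{a-1}(\theta-\theta')\le\theta^a$ for integers $a\ge1$.

Part 3 follows from $\|\chi_S\|=(1+\theta_0)^{|S|}\le e^{1/8}$ for $|S|\le k$.

For part 4, note that $|\tanh|\le1$ on the strip $|\mathrm{Im}\,z|\le\pi/4$. By Cauchy's estimate, $|\tanh^{(a)}|\le a!\,2^a$ on the real line. The difference $\partial_I(\tanh f_j)(x)$ is the average, over $y\in[-1,1]^I$, of the ordinary mixed derivative of $y\mapsto\tanh f_j(x^{I\to y})$. By the chain rule, for $I\ne\emptyset$,

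$$
|\partial_I\tanh f_j|_\infty\le\sum_{a\ge1}2^a\sum_{(U_1,\dots,U_a)}\prod_{l=1}^a|\partial_{U_l}f_j|_1,
$$

where the inner sum is over ordered partitions of $I$ into $a$ nonempty sets. Moreover,

$$
\sum_{U\ne\emptyset}\theta_0^{|U|}|\partial_Uf_j|_1\le\lambda\left[(1+\theta_0)^k-1\right]\le\lambda\left[e^{1/(8\lambda)}-1\right]\le\tfrac14 .
$$

Hence $\|\tanh f_j\|\le1+\sum_{a\ge1}2^a4^{-a}=2$. The remaining claims follow from (1) and part 1. ∎

In particular, a score of length $m$ and mass $A$ has norm at most $2^mA$.

Let $h:=1/(2^{13}k\lambda)$. For a word $w$, let $V$ be the set of sites that occur in it. Let $E_w(t)$ be the event that the updates of sites in $V$ during $(0,t]$, listed in order with their outcomes, form exactly $w$. Sites outside $V$ are unrestricted. Write $\mathbb E_x$ for expectation when $X(0)=x$.

**Lemma 2 (Extrapolation).** *For each $m\ge1$ and $\eta\in(0,1)$ there is an explicit polynomial $\phi$, depending only on $m,\eta,k,\lambda$, of degree $O(m+\ln(1/\eta))$, with*

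$$
\max_{u\in[0,1]}|\phi(u)|\le(Cmk\lambda)^m\eta^{-5}.
$$

*For every word $w$ of length $m$, every function $g$ and every state $x$,*

$$
\left|R_wg(x)-\int_0^1\phi(u)\,\mathbb E_x\!\left[1_{E_w(hu)}\,g(X(hu))\right]du\right|\le\eta\|g\| .
$$

**Proof.** The dynamics killed at the first update of a site in $V$ has generator

$$
\mathcal Gg=\sum_{j\notin V}(\tanh f_j-x_j)\,\partial_jg-|V|g .
$$

By Lemma 1, $\|\tanh f_j-x_j\|\le4$. Hence, for $0\le\theta'<\theta\le\theta_0$,

$$
\|\mathcal Gg\|_{\theta'}\le\left(\frac4{\theta-\theta'}+m\right)\|g\|_\theta.\tag{A.1}
$$

Let $R_1,\dots,R_m$ be the operators of the letters of $w$. Let $F(t):=\mathbb E_x[1_{E_w(t)}g(X(t))]$. Integrating over the times of the $m$ updates,

$$
F(t)=\int_{0<t_1<\dots<t_m<t}e^{t_1\mathcal G}R_1e^{(t_2-t_1)\mathcal G}\cdots R_me^{(t-t_m)\mathcal G}g(x)\,dt_1\cdots dt_m .
$$

The state space is finite, so the exponentials can be expanded and integrated term by term. This gives

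$$
F(t)=\sum_{q\ge0}\frac{c_q\,t^{m+q}}{(m+q)!},\qquad c_q:=\sum_{q_0+\dots+q_m=q}\mathcal G^{q_0}R_1\mathcal G^{q_1}\cdots R_m\mathcal G^{q_m}g(x).
$$

Here $c_0=R_wg(x)$. For $q\ge1$, apply (A.1) to each of the $q$ factors $\mathcal G$, lowering $\theta$ by $\theta_0/q$ each time. Each of the $\binom{m+q}{m}$ summands of $c_q$ is then at most $2^m[32k\lambda(m+q)]^q\|g\|$ in modulus. Since $(m+q)^q/q!\le e^{m+q}$ and $32ek\lambda h\le1/64$,

$$
\frac{m!\,|c_q|\,h^q}{(m+q)!}\le(2e)^m64^{-q}\|g\| .\tag{A.2}
$$

Put $q_*:=8m+\lceil\log_2(1/\eta)\rceil$ and $D:=m+q_*$. Let $\mathrm L_l$ be the Legendre polynomials on $[0,1]$. They are orthogonal, with $|\mathrm L_l|\le1$ and $\int_0^1\mathrm L_l^2=1/(2l+1)$. The coefficient of $u^m$ in $\mathrm L_l$ is $e_l:=(-1)^{l+m}\binom lm\binom{l+m}m$, so $|e_l|\le8^l$. Define

$$
\phi_0:=\sum_{l=0}^D(2l+1)e_l\mathrm L_l,\qquad\phi:=m!\,h^{-m}\phi_0 .
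$$

Integration against $\phi_0$ extracts the coefficient of $u^m$ from any polynomial of degree at most $D$. Also, $|\phi_0|\le(D+1)^28^D\le32^D$, which gives the stated bound on $\phi$. By (A.2),

$$
\left|\int_0^1\phi(u)F(hu)\,du-c_0\right|\le32^{m+q_*}(2e)^m\sum_{q>q_*}64^{-q}\|g\|\le2^{8m-q_*}\|g\|\le\eta\|g\| .\qquad∎
$$

Define $\bar Pg(x):=\int_0^1\mathbb E_xg(X(t))\,dt$. The next lemma takes the place of a mixing condition.

**Lemma 3.** *Let $g\ge0$ be nonzero. If $y$ is within distance $m\ge1$ of $x$, then*

$$
\bar Pg(x)\ge(mke^\lambda)^{-Cm}\,\frac{g(y)^6}{\|g\|^5}.
$$

**Proof.** Assume $g(y)>0$. Choose a word $w$ of length $m$ that carries $x$ to $y$, padding it with letters $(1,y_1)$ if necessary. Then $R_wg(x)\ge\kappa^mg(y)$. Apply Lemma 2 with $\eta=\kappa^mg(y)/(2\|g\|)$. Since $g\ge0$ and $h\le1$,

$$
\tfrac12\kappa^mg(y)\le(Cmk\lambda)^m\eta^{-5}\int_0^1\mathbb E_xg(X(hu))\,du\le(Cmk\lambda)^m\eta^{-5}h^{-1}\bar Pg(x).
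$$

Substitute the values of $\eta$, $\kappa$ and $h$. ∎

From now on, $T=2B$ for an integer $B$. The intervals $(2b,2b+2]$, $b=0,\dots,B-1$, are called blocks. Define the random probability measure $\nu$ by

$$
\nu(g):=\frac1B\sum_{b=0}^{B-1}\bar Pg(X(2b)).
$$

**Lemma 4.** *Let $\mathcal F$ be a fixed nonempty family of subsets of $[n]$, and let $\eta\in(0,1)$. Suppose that*

$$
B\ge(mke^\lambda)^{Cm}\eta^{-12}\ln(n|\mathcal F|/\delta).
$$

*There are statistics $\hat\nu(\chi_S\omega_w)$ such that, with probability at least $1-\delta$,*

$$
|\hat\nu(\chi_S\omega_w)-\nu(\chi_S\omega_w)|\le\eta
$$

*for all $S\in\mathcal F$ and all words $w$ of length between $1$ and $m$. After one pass through the data, each statistic can be computed in time $B(m+|S|+\ln(2/\eta))^{O(1)}$.*

**Proof.** Draw $\xi_0,\dots,\xi_{B-1}$ uniformly from $[0,1]$, independently of each other and of the trajectory. Put $t_b:=2b+\xi_b$. Let $E_{w,b}(t)$ be the event $E_w(t)$ shifted to start at time $t_b$. Take $\phi$ from Lemma 2, for the length of $w$ and accuracy $\eta/2$. Define $\hat\nu(\chi_S\omega_w)$ as the average over $b$ of

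$$
Y_b:=\chi_S(X(t_b))\int_0^1\phi(u)1_{E_{w,b}(hu)}\,du .
$$

The variable $Y_b$ is determined by $\xi_b$ and the data up to time $2b+2$. Condition on the data up to time $2b$ and on $\xi_0,\dots,\xi_{b-1}$. By the Markov property at $t_b$ and Lemma 2 with $g=1$, the conditional mean of $Y_b$ is within $\eta/2$ of $\bar P(\chi_S\omega_w)(X(2b))$.

Also, $|Y_b|\le(Cmk\lambda)^m\eta^{-5}$. Apply the Azuma–Hoeffding inequality and a union bound over at most $2(2n)^m|\mathcal F|$ pairs $(w,S)$.

To compute $Y_b$, it is enough to read the first $m+1$ updates after $t_b$ at the sites of $w$. The set of $u$ for which the event holds is an interval, and $\phi$ is a polynomial. ∎

The statistics are extended to linear combinations by linearity. With $\mathcal F=\{\emptyset\}$, every score of length $m$ and mass $A$ is then estimated within $A\eta$. The guarantee is simultaneous over words, so scores may be chosen after seeing the data.

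By a Poisson tail bound, every site has at most $3T$ updates, except with probability $ne^{-T}$. This is assumed in all bounds on running time. An algorithm that exceeds its stated time is stopped.

### A.1.2 Proof of Proposition 1

If $r>k$, then $r\ge3$ and $((r-1)e^\lambda)^{r-1}<1/\tau$. Since $r\le(r-1)^2$ and $2r\le3(r-1)$, this gives $\Gamma\le\tau^{-3}$. The first claim follows.

**The functions (2) and (3) are scores.** The word

$$
(j,+)(l,+)(j,+)^c(l,-)(j,+)^{2r-c}
$$

has weight

$$
p_j^+(x)\,p_l^+(x^{j\to+})\,p_l^-(x^{j\to+})\,p_j^+(x^{l\to+})^c\,p_j^+(x^{l\to-})^{2r-c}.
$$

By the binomial theorem, $H_{j,l}$ is a score of length $2r+3$ and mass one.

For $G_J$, fix $a$ and $z$, and define words recursively by

$$
w_0:=(j_0,+)^{a_0},\qquad w_l:=(j_l,z_l)\,w_{l-1}\,(j_l,-z_l)\,(j_l,+)^{a_l+1}.
$$

Start $w_d$ from the state obtained from $x$ by setting all sites of $J$ to $+1$. Each subword $w_l$ returns $j_0,\dots,j_l$ to $+1$. Hence, at every update of $j_l$, the probability of the outcome $+1$ is $P_l(x,z)$. The weight of $w_d$ is therefore

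$$
\prod_{l=1}^dP_l^2(1-P_l)\prod_{l=0}^dP_l^{a_l},
$$

and $w_d$ ends in the state in which it started.

It follows that $\omega_{w_+}u_{J,a}^2$ is an average, with signs, of the weights of the words $w_+w_dw_d'$, where $w_d$ and $w'_d$ correspond to two choices of $z$. There are at most $2^{9r}$ vectors $a$ with $|a|\le8r$. Thus $G_J$ is a score of length $23r$ and mass $2^{9r}$, built from at most $2^{11r}$ words. In particular,

$$
\|H_{j,l}\|\le\Gamma^{O(1)},\qquad\|G_J\|\le\Gamma^{O(1)}.\tag{A.3}
$$

The next lemma shows that few scores can be large.

**Lemma 5.** *For each $j$, $\sum_l|\partial_lp_j^+|_\infty\le16k\lambda$. For each $i$, $\sum_J|G_J|_\infty\le\Gamma^{O(1)}$, where the sum is over all sequences with $j_0=i$.*

**Proof.** The first sum is at most $\|p_j^+\|/\theta_0\le16k\lambda$.

For the second, fix $d$ and $a$. Define

$$
g_0:=(p_{j_0}^+)^{a_0},\qquad g_l:=\left(Z_{j_0,+}\cdots Z_{j_{l-1},+}\left[(p_{j_l}^+)^{a_l+2}p_{j_l}^-\right]\right)\partial_{j_l}g_{l-1}.
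$$

Since $P_l$ does not depend on $z_1,\dots,z_l$, we have $g_d=u_{J,a}$. Let $\theta_l:=\theta_0(1-l/k)$. By Lemma 1, for fixed $j_0,\dots,j_{l-1}$,

$$
\sum_{j_l}\|g_l\|_{\theta_l}\le2^{a_l+3}\,\frac k{\theta_0}\,\|g_{l-1}\|_{\theta_{l-1}} .
$$

Hence

$$
\sum_{j_1,\dots,j_d}|u_{J,a}|_\infty\le2^{8r+3k}(8k^2\lambda)^k\le\Gamma^{O(1)}.
$$

Now sum over $a$ and $d$, using $|u_{J,a}|\le1$ and $\omega_{w_+}\le1$. ∎

Put $\gamma:=\kappa/(4kre^\lambda)$, so that $\gamma\ge(re^\lambda)^{-5}$. The next lemma shows that weak influences cannot hide a derivative of $\psi$.

**Lemma 6.** *Let $J=(j_0,\dots,j_d)$ and $I=\{j_0,\dots,j_d\}$. Suppose that $|\partial_I\psi(y)|\ge\tau$. Suppose also that $|\partial_{j_{l'}}p_{j_l}^+|\le\gamma$ for all $l<l'$, at every state that agrees with $y$ outside $I$. Then $G_J(y)\ge\Gamma^{-O(1)}$.*

**Proof.** Define

$$
\Phi(t_0,\dots,t_d):=\frac{\ln t_0-\ln(1-t_0)}{2\prod_{l=1}^dt_l^2(1-t_l)}.
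$$

Write $P(z)$ for the vector with entries $P_l(y,z)$. By (1), $f_{j_0}=\frac12\ln(p_{j_0}^+/p_{j_0}^-)$. Therefore

$$
\partial_I\psi(y)=2^{-d}\sum_zz_1\cdots z_d\,\Phi(P(z))\prod_{l=1}^dP_l^2(1-P_l).\tag{A.4}
$$

Let $P^*:=P(1,\dots,1)$. On the closed complex polydisc of radius $\kappa/2$ about $P^*$, each $t_l$ and each $1-t_l$ has real part at least $\kappa/2$ and modulus at most one. Hence $\Phi$ is holomorphic there, and

$$
|\Phi|\le(2/\kappa)^{3k}\le\Gamma^6 .
$$

The last step uses $2/\kappa\le(re^\lambda)^2$.

By hypothesis, $|P_l(y,z)-P_l^*|\le2k\gamma$. So $P^*+t(P(z)-P^*)$ stays in the polydisc for complex $t$ with $|t|\le re^\lambda$. Let $\tilde\Phi$ be the Taylor polynomial of $\Phi$ about $P^*$ of total degree $8r$. Cauchy's estimate in the variable $t$ gives

$$
|\Phi(P(z))-\tilde\Phi(P(z))|\le\Gamma^6\sum_{q>8r}(re^\lambda)^{-q}\le\Gamma^{-2}\le\tau/2 .
$$

By Cauchy's estimate on the polydisc, each Taylor coefficient of $\tilde\Phi$ is at most $\Gamma^6(2/\kappa)^{8r}$ in modulus. Expand $\tilde\Phi$ as $\sum_{|a|\le8r}c_a\prod_lt_l^{a_l}$. Since $0\le P_l^*\le1$,

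$$
\sum_a|c_a|\le2^{9r}\,2^{8r}\,\Gamma^6(2/\kappa)^{8r}\le\Gamma^{O(1)} .
$$

The coefficients $c_a$ do not depend on $z$. Replacing $\Phi$ by $\tilde\Phi$ in (A.4) therefore gives

$$
\Big|\sum_ac_au_{J,a}(y)\Big|\ge\tau/2\ge1/(2\Gamma).
$$

Hence $|u_{J,a}(y)|\ge\Gamma^{-O(1)}$ for some $a$. Finally, $\omega_{w_+}\ge\kappa^k$. ∎

**Every visible set has large scores.** Let $S$ be $\tau$-visible, with $i\in S$. Fix a block $b$ and put $x=X(2b)$. Choose $y$ within distance $k$ of $x$ with $|\partial_S\psi(y)|\ge\tau$. Let $Q$ be the set of states that agree with $y$ outside $S$. Call an ordered pair $(j,l)$ of distinct sites of $S$ *strong* if $|\partial_lp_j^+|>\gamma$ somewhere on $Q$.

Build a sequence as follows. Select $j_0=i$. Whenever a site $j$ is selected, remove every remaining site $l$ for which $(j,l)$ is strong, and call $j$ the *parent* of $l$. Then select the smallest site of $S$ that is neither selected nor removed, and repeat.

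This produces a sequence $J=(j_0,\dots,j_d)$ in which no pair $(j_l,j_{l'})$ with $l<l'$ is strong. Every other site of $S$ has a parent in $J$. Call the sequence, together with the parent assignment, the *certificate* of the block. Its scores are of two kinds:

- $H_{j,l}$, for each removed site $l$ and its parent $j$;
- $G_{J'}$, for each initial segment $J'$ of $J$ with at least two entries.

Each of these scores is at least $\Gamma^{-O(1)}$ somewhere on $Q$. For the first kind, $H_{j,l}\ge\kappa^3\gamma^{2r}$ at a state that makes the pair strong. For the second kind, let $I$ be the set of sites in $J'$. The value $\partial_S\psi(y)$ is an average, with signs, of values of $\partial_I\psi$ on $Q$. So $|\partial_I\psi|\ge\tau$ at some state of $Q$, and Lemma 6 applies there.

All states of $Q$ are within distance $2k$ of $x$. By Lemma 3 and (A.3), there is an absolute constant $c$ such that $\bar Pg(X(2b))\ge\Gamma^{-c}$ for every score $g$ of the certificate.

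A certificate is determined by the map that sends each removed site to its parent and each selected site to itself. So there are at most $k^k\le\Gamma$ certificates for the pair $(S,i)$. One of them occurs in at least $B/\Gamma$ blocks. Its scores are nonnegative, so each of them satisfies

$$
\nu(g)\ge\Gamma^{-c-1}\ge3\sigma,\qquad\text{where }\sigma:=\Gamma^{-c-2}.
$$

**Conclusion.** Apply Lemma 4 with $\mathcal F=\{\emptyset\}$, $m=23r$ and $\eta=2^{-9r}\sigma$. It requires $B=\Gamma^{O(1)}\ln(n/\delta)$ blocks. With the required probability, all the scores are estimated within $\sigma$.

On this event, the sequence of the certificate above is retained, and all its parent pairs are accepted. Hence $S\in\mathcal S_i$.

On the same event, every score that passes its test has supremum at least $\sigma$. By Lemma 5, at most $\Gamma^{O(1)}$ sequences are retained for each $i$. An accepted pair satisfies

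$$
|\partial_lp_j^+|_\infty\ge\sigma^{1/(2r)}=(re^\lambda)^{-(c+2)/2}.
$$

By Lemma 5 again, each $j$ has at most $(re^\lambda)^{O(1)}$ accepted pairs $(j,l)$. Each retained sequence therefore contributes at most $(re^\lambda)^{O(k)}\le\Gamma^{O(1)}$ sets to $\mathcal S_i$.

In total, $n^2\Gamma^{O(1)}$ scores are evaluated, each in time $B\,\Gamma^{O(1)}$. ∎

### A.1.3 Proof of Theorem 1

Fix $i$ and write $f=f_i$. For any multilinear polynomial $g$, any set $A$ and any state $x$, Taylor's formula for $\partial_Ag$ about $x$, evaluated at the origin, gives

$$
g_A=\sum_{U\supseteq A}(-1)^{|U\setminus A|}\chi_{U\setminus A}(x)\,\partial_Ug(x).\tag{A.5}
$$

Call $U$ a *face* if it is contained in a term of $f$. There are at most $2^ks$ faces, and $\partial_Uf\equiv0$ for every other $U$.

**Choice of parameters.** Let $\zeta:=\varepsilon/(2^{k+2}s)$. Suppose that $g$ has degree at most $k$ and $|g|_1\le2\lambda$. Then $\|g^2\|\le16\lambda^2$ by Lemma 1. By Lemma 3, there is a number $\beta=\Theta^{-O(1)}\le1$ such that, for all such $g$ and all $x$,

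$$
\bar P(g^2)(x)<\beta\quad\Longrightarrow\quad|g(y)|\le\zeta\ \text{ for all }y\text{ within distance }k\text{ of }x.\tag{A.6}
$$

Put

$$
\rho:=\frac{\kappa\beta}{48\lambda^2},\qquad\tau:=\frac{\rho}{2^ks^2},
$$

and apply Proposition 1 with this $\tau$. Then $\Gamma\le\Theta^{O(1)}$. Each of the finitely many events used below is given a constant fraction of the failure probability $\delta$.

**Approximation error.** Let $i\in S$ and $|\psi_S|\ge\rho/s$. Apply (A.5) to $f$ with $A=S\setminus\{i\}$. For every $x$, some face $U\supseteq A$ has $|\partial_Uf(x)|\ge\tau$. Hence $|\partial_S\psi(y)|=|\partial_Af(y)|\ge\tau$ for some $y$ that differs from $x$ only in $U\setminus A$. So $S$ is $\tau$-visible and belongs to $\mathcal S_i$.

Let $f^\circ$ be the part of $f$ that corresponds to sets in $\mathcal S_i$. Then $f^\circ$ is feasible in Step 4, and $|f^\circ-f|_\infty\le\rho$.

**Optimization error.** We use Theorem 1 of Jaggi (2013). If a concave function has second derivative at least $-\bar C$ along every chord of a compact convex set, parametrized by $[0,1]$, then $q\ge1$ Frank–Wolfe steps come within $2\bar C/(q+2)$ of its maximum.

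Here $(\ln\cosh)''\le1$, so we can take $\bar C=4\lambda^2T$. After $\lceil8\lambda^2/\rho\rceil$ steps, the iterate $\hat f$ satisfies

$$
L_{i,T}(\hat f)\ge L_{i,T}(f^\circ)-\rho T.\tag{A.7}
$$

Each step uses only the updates of sites that occur in $\mathcal S_i$, and takes time $\Theta^{O(1)}T$.

**Estimation error.** Define the martingale

$$
M_i(t):=N_{i,+}(t)-N_{i,-}(t)-\int_0^t\tanh f_i(X(u))\,du .
$$

The total jump rate at site $i$ is one, and $e^u-1-u\le u^2$ for $|u|\le1$. Hence

$$
\exp\Big\{a\int_0^t\chi_A(X(u-))\,dM_i(u)-a^2t\Big\}
$$

is a supermartingale for $|a|\le1$. Taking $a=\pm\rho/2$ gives

$$
\Pr\Big(\Big|\int_0^T\chi_A\,dM_i\Big|>\rho T\Big)\le2e^{-\rho^2T/4}.
$$

Also, $\int_{2b}^{2b+1}\chi_A(X(t))\,dt$ is bounded by one and has conditional mean $\bar P\chi_A(X(2b))$ given the data up to time $2b$. So the Azuma–Hoeffding inequality applies to the average of these integrals.

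Take $B\ge Ck\rho^{-2}\ln(n/\delta)$. By a union bound, the following hold for all $i$ and all $A$ with $|A|\le2k$:

$$
\Big|\int_0^T\chi_A\,dM_i\Big|\le\rho T,\qquad\Big|\frac1B\sum_b\int_{2b}^{2b+1}\chi_A(X(t))\,dt-\nu(\chi_A)\Big|\le\rho.\tag{A.8}
$$

These bounds are uniform in $A$, so it does not matter that the list depends on the same data.

For feasible $g$,

$$
L_{i,T}(g)-L_{i,T}(f)=\int_0^T(g-f)\,dM_i-\int_0^T\Delta(g,f)\,dt,
$$

where

$$
\Delta(g,f):=\ln\cosh g-\ln\cosh f-(g-f)\tanh f .
$$

By Taylor's theorem, $\kappa(g-f)^2\le\Delta(g,f)\le(g-f)^2/2$. Insert this identity in (A.7). Using (A.8) and $|\hat f-f^\circ|_1\le2\lambda$,

$$
\frac\kappa T\int_0^T(\hat f-f)^2dt\le\frac1T\int_0^T(\hat f-f^\circ)\,dM_i+\frac{\rho^2}2+\rho\le4\lambda\rho .
$$

The polynomial $(\hat f-f)^2$ has degree at most $2k$ and $|(\hat f-f)^2|_1\le4\lambda^2$. By the second part of (A.8),

$$
\nu\big((\hat f-f)^2\big)\le\frac{8\lambda\rho}\kappa+4\lambda^2\rho\le\frac\beta4 .
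$$

**Recovery of the coefficients.** By Markov's inequality, at least three quarters of the blocks satisfy $\bar P((\hat f-f)^2)(X(2b))<\beta$. Call these blocks good. At $x=X(2b)$ for a good block, (A.6) gives

$$
|\partial_U\hat f(x)-\partial_Uf(x)|\le\zeta\quad\text{for every }U .
$$

For $|U|\ge k$, both derivatives are zero.

In each block, put $d_U:=\partial_U\hat f(x)$ if its modulus exceeds $\zeta$, and $d_U:=0$ otherwise. Only subsets of the terms of $\hat f$ need to be examined. In a good block, $d_U=0$ unless $U$ is a face, and $|d_U-\partial_Uf(x)|\le2\zeta$ for faces.

Substitute $d_U$ for the derivatives in (A.5). In a good block, this estimates every coefficient of $f$ within $2^{k+1}s\zeta=\varepsilon/2$. The median over blocks has the same accuracy.

Finally, replace by zero every median of modulus at most $\varepsilon/2$. The error is then at most $\varepsilon$, and zero coefficients are estimated exactly. Let $\hat\psi_S$ be the resulting estimate of the coefficient of $\chi_{S\setminus\{i\}}$ in $f_i$, for $i=\min S$.

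All requirements on $B$ are met with $B=\Theta^{O(1)}\ln(n/\delta)$. Steps 4 and 5 take total time $\Theta^{O(1)}n\ln(n/\delta)$. ∎

### A.1.4 Proof of Theorem 2

Let $H$ be the function (2) with the exponent $2r$ replaced by $2$. It is a score of length five and mass one, so $\|H\|\le32$. If $\{j,l\}$ is not an edge, then $H\equiv0$.

If $\{j,l\}$ is an edge, take a maximal term $S$ that contains it and has $|\psi_S|\ge\alpha$. Then $\partial_S\psi\equiv\psi_S$. So every state is within distance $k$ of some $y$ with $|\partial_lf_j(y)|\ge\alpha$. At this state, $|\partial_lp_j^+(y)|\ge\kappa\alpha$, and hence $H(y)\ge\kappa^5\alpha^2$.

By Lemma 3, $\nu(H)\ge(ke^\lambda)^{-Ck}\alpha^{12}$. Use Lemma 4 to estimate $\nu(H)$ within one third of this bound, for every pair. Declare an edge when the estimate exceeds half of the bound. ∎

### A.1.5 Proof of Theorem 3

Fix $i$ and write $f=f_i$. Put $D:=\lceil\log_2(2s)\rceil$ and $K:=(2s)^D$.

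A *filter* $\Pi$ of size at most $q$ is a conjunction of at most $q$ conditions of the form "$j\in S$" or "$j\notin S$". The polynomial $\Pi g$ keeps the terms $S$ of $g$ that satisfy the conditions. Define

$$
|g|_*:=\max_\Pi\nu\big((\Pi g)^2\big)^{1/2},
$$

where the maximum is over filters of size at most $D$.

**Lemma 7.** *If $g$ has at most $2s$ terms, then $K^{-1}\max_S|g_S|\le|g|_*\le|g|_1$.*

**Proof.** The upper bound is immediate. For the lower bound, we claim the following. On a family of $M$ sets, the indicator of any one member is a sum, with signs, of at most $M^{\log_2M}$ filters of size at most $\log_2M$.

For $M=1$, use the empty filter. For $M\ge2$, let $Y$ be the set of sites that belong to more than half of the members. If $S\ne Y$ is a member, choose a site at which $S$ and $Y$ differ. At most $M/2$ members agree with $S$ at that site. Impose this condition and use induction on those members.

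If $Y$ is a member, its indicator is one minus the sum of the other indicators. In either case, at most $M(M/2)^{\log_2M-1}\le M^{\log_2M}$ filters are used. This proves the claim.

Apply the claim to the terms of $g$. Then $g_S\chi_S$ is a signed sum of at most $K$ polynomials $\Pi g$. Use the triangle inequality in $L_2(\nu)$. ∎

Define

$$
\varepsilon_t:=\varepsilon\,(12s^2K)^{t-D}\quad(0\le t\le D),\qquad\eta:=\varepsilon_0^2/(9\lambda^2).
$$

Then $\ln(1/\eta)=O(D^3+\ln(\lambda/\varepsilon))$.

**Lemma 8.** *Take $B=(mn)^{O(m)}\ln(1/\delta)$, with $m$ as in Theorem 3. With probability at least $1-\delta$, the quantities*

$$
\nu(\chi_S),\qquad\nu(\chi_S\,\Pi f),\qquad\nu(\Pi f\cdot\Pi'f)
$$

*can all be estimated within $\eta$. This holds simultaneously for all $i$, all $S\subseteq[n]$ and all filters of size at most $2D$. Each estimate takes time $(mn)^{O(m)}\ln(1/\delta)$.*

**Proof.** A filter with consistent conditions has the form $S\cap A=A_0$, for some $A_0\subseteq A$. Then

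$$
\Pi f(x)=\chi_{A_0}(x)\,2^{-|A|}\sum_{z\in\{-1,1\}^A}\chi_{A_0}(z)f(x^{A\to z}).
$$

Let $V$ consist of $i$ and the sites in the two filters, so that $|V|\le4D+1$. Split according to the value of $x$ on $V$, and expand the indicator of each value in monomials. This writes $\Pi f\cdot\Pi'f$ as a linear combination of functions

$$
\chi_S(x)\,f(x^{V\to z})\,f(x^{V\to z'}),
$$

with coefficients whose absolute values sum to at most $2^{|V|}$.

The geometric series gives

$$
Z_{j,v}=\sum_{a\ge0}R_{j,-v}^aR_{j,v}.
$$

Define also

$$
\Lambda:=\sum_{a\ge1}\frac{R_{i,+}^a-R_{i,-}^a}{2a}.
$$

By the logarithmic series, $\Lambda g=fg$ whenever $g$ does not depend on $x_i$. Hence

$$
f(x^{V\to z})f(x^{V\to z'})=\Big(\prod_{j\in V}Z_{j,z_j}\Big)\Lambda\Big(\prod_{j\in V}Z_{j,z'_j}\Big)\Lambda1\,(x).
$$

This is a product of $\ell:=2|V|+2$ series. In each of them, the term of index $a$ has operator norm at most $e^{-\kappa a}$ for $|\cdot|_\infty$. Discard the products whose indices sum to more than an integer $E$. The uniform error is at most

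$$
e^{-\kappa E/2}\Big(\sum_{a\ge0}e^{-\kappa a/2}\Big)^\ell\le e^{-\kappa E/2}(4/\kappa)^\ell .
$$

This is at most $2^{-|V|}\eta/2$ for some

$$
E=O\big(e^{2\lambda}[\lambda D+\ln(1/\eta)]\big)=O(m).
$$

What remains is a score of length $O(m)$. It involves $2^{O(m)}$ words, with coefficients at most one in modulus. The function $\chi_S\Pi f$ is treated in the same way, with one factor $f$. The function $\chi_S$ equals $\chi_S(\omega_{(1,+)}+\omega_{(1,-)})$.

Apply Lemma 4 with $k=n$, with $\mathcal F$ the family of all subsets of $[n]$, and with accuracy $2^{-O(m)}$. The stated bounds follow because $e^\lambda\le m$. ∎

Work on the event of Lemma 8. For $t=0,\dots,D$, we construct a procedure that takes a filter $\Pi$ of size at most $D-t$ and returns a polynomial. It has the following guarantee. *If $\Pi f$ has fewer than $2^t$ terms, then every term of the output is a term of $\Pi f$, and all coefficients are correct within $\varepsilon_t$.*

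At level $0$, return zero. At level $t\ge1$, proceed as follows. The analysis assumes that $\Pi f$ has fewer than $2^t$ terms.

**Splitting and testing.** For each site $j$, run level $t-1$ on the two filters $\Pi'$ obtained by adding "$j\in S$" or "$j\notin S$" to $\Pi$. Accept an output $g$ if it meets three requirements:

- it has at most $s$ terms;
- its coefficients are at most $2\lambda$ in modulus;
- the estimate of $|\Pi'f-g|_*^2$ is at most $2s^2\varepsilon_{t-1}^2$.

The estimate is obtained by expanding the squares and using Lemma 8. Its error is at most $(1+2s\lambda)^2\eta\le s^2\varepsilon_{t-1}^2$. If some $j$ has no accepted output, return zero.

For each $j$, one of the two polynomials $\Pi'f$ has fewer than $2^{t-1}$ terms. By induction, its output satisfies $|\Pi'f-g|_1\le s\varepsilon_{t-1}$, and is accepted.

Conversely, every accepted output has $|\Pi'f-g|_*\le2s\varepsilon_{t-1}$. By Lemma 7, its coefficients are correct within $\bar e:=2sK\varepsilon_{t-1}$.

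**Merging.** For each $j$, choose one of the two conditions whose output was accepted. Exactly one set $Y\subseteq[n]$ satisfies none of the $n$ chosen conditions.

For $S\ne Y$, read the coefficient from the output of the first chosen condition that $S$ satisfies. Replace it by zero if its modulus is at most $\bar e$. Only sets that occur in the outputs need to be examined. The resulting polynomial $g'$ has no false terms, and its coefficients at sets other than $Y$ are correct within $2\bar e$.

Thus $\Pi f-g'$ differs from $(\Pi f)_Y\chi_Y$ by a polynomial with $|\cdot|_1\le2s\bar e$. The estimate of $\nu(\chi_Y(\Pi f-g'))$ is therefore within

$$
2s\bar e+(1+2s\lambda)\eta\le3s\bar e
$$

of $(\Pi f)_Y$. Use it as the coefficient of $\chi_Y$, unless its modulus is at most $3s\bar e$, in which case use zero. All errors are now at most $6s\bar e=\varepsilon_t$, and there are no false terms. This proves the guarantee.

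Since $s<2^D$, level $D$ with the empty filter estimates $f$ as required. Do this for every $i$, and read $\hat\psi_S$ from $i=\min S$. There are $n^{O(D)}$ calls, each using $(ns)^{O(1)}n^{O(D)}$ estimates from Lemma 8. The total time is $(mn)^{O(m)}\ln(1/\delta)$. ∎

### A.1.6 Proof of Theorem 4

Choose disjoint sets $V_1,\dots,V_{k-1}\subseteq[n]\setminus\{1\}$, each of size $M$. Let $\bar x_l$ be the average of $x$ over $V_l$. Put

$$
\mu:=\tanh(\lambda/2),\qquad v:=1-\mu^2,\qquad a:=3\varepsilon\mu^{-(k-1)}.
$$

Define

$$
\psi^0(x):=\frac\lambda2\sum_{l}\sum_{j\in V_l}x_j,\qquad g(x):=a\,x_1\prod_{l=1}^{k-1}(\bar x_l-\mu),\qquad\psi^1:=\psi^0+g .
$$

Since $\mu\ge2/3$, we have $|g|_1\le a2^{k-1}\le3^k\varepsilon\le\lambda/2$. Site $1$ lies in $(M+1)^{k-1}$ terms of $\psi^1$, and every other site lies in at most $(M+1)^{k-2}+1$. So both fields satisfy Conditions 2 and 3. Their coefficients of $x_1$ differ by $3\varepsilon$.

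Start both chains from the equilibrium law $\pi^0$ of $\psi^0$, which is a product measure. Let $\mathbb P_0$ and $\mathbb P_1$ be the laws of the observations. The estimator distinguishes them with both error probabilities at most $1/4$. By Pinsker's inequality, $\mathrm{KL}(\mathbb P_0,\mathbb P_1)\ge1/2$.

The update times have the same law in both models. An update of site $j$ contributes

$$
\Delta(\partial_j\psi^1,\partial_j\psi^0)\le(\partial_jg)^2/2
$$

to the divergence, with $\Delta$ as in Section A.1.3. Under $\mathbb P_0$ the chain is stationary. Under $\pi^0$ the variables $\bar x_l-\mu$ are independent, with mean zero and variance $v/M$. By the chain rule,

$$
\mathrm{KL}(\mathbb P_0,\mathbb P_1)\le\frac T2\sum_j\mathbb E_{\pi^0}(\partial_jg)^2=\frac{Ta^2}{2}\cdot\frac{v^{k-1}+(k-1)v^{k-2}}{M^{k-1}}\le\frac{Tka^2v^{k-2}}{2M^{k-1}} .
$$

Hence

$$
T\ge\frac{M^{k-1}\mu^{2(k-1)}}{9k\,\varepsilon^2v^{k-2}}.
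$$

The result follows from $M\ge(M+1)/2$, $\mu^2\ge1/2$ and $v\le4e^{-\lambda}$. ∎

### A.1.7 Proof of the Corollaries

**Corollary 1.** Each site lies in at most $\lambda/\alpha$ maximal terms, and every term is contained in a maximal one. So Condition 3 holds with $s=\lceil2^k\lambda/\alpha\rceil$. Apply Theorem 1 with accuracy $\min\{\varepsilon,\alpha/2\}$. The estimate has no false terms and retains every maximal term. Hence $\hat\psi$ and $\psi$ have the same maximal terms. ∎

**Corollary 2.** Apply Theorem 1 with $s=M$ and accuracy $\varepsilon/M$. There are no false terms, so $|\hat\psi-\psi|_\infty\le\varepsilon$. The two normalizing constants then differ by a factor of at most $e^\varepsilon$. ∎

**Corollary 3.** No term has more than $d+1$ elements, so we may assume $k\le d+1$. Condition 3 holds with $s=(d+1)^{k-1}$. Substitute these bounds in $\Theta$. ∎
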